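\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
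\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Supports of Whittaker-equivariant distributions]{Supports of Whittaker-equivariant distributions on $p$-adic groups, and non-vanishing of spherical Bessel functions for all spherical pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Spherical Bessel function, Whittaker model, orbital integral}
\subjclass[2020]{22E35, 22E50, 20G25, 46F99}

\begin{abstract}
We show that a non-zero distribution of bounded depth on a reductive $p$-adic group, equivariant under a non-degenerate character of a maximal unipotent subgroup, has Zariski dense support. Hence spherical Bessel functions are non-zero for every spherical pair, which answers a question of Aizenbud, Gourevitch and Kemarsky. We also prove the density of regular Whittaker orbital integrals, conjectured by Aizenbud, Gourevitch and Sayag, and extend the local integrability of Bessel distributions from split groups to all reductive groups.
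\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a non-Archimedean local field of characteristic zero and $\mathbf G$ a connected reductive group over $F$, not necessarily quasi-split. Fix a minimal parabolic subgroup $\mathbf P$ with unipotent radical $\mathbf U$, and a closed subgroup $\mathbf H\subset\mathbf G$. We write $G,P,U,H$ for the groups of $F$-points and $\cN\subset\fg^*$ for the nilpotent cone. Fix a non-degenerate character $\psi$ of $U$ and a character $\chi$ of $H$. The group $U\times H$ acts on $G$ by $(u,h)x=uxh^{-1}$, and hence on the space $\Sc^*(G)$ of distributions. We call $\mathbf H$ \emph{spherical} if $G$ has an open $P\times H$-double coset, and then denote by $S$ the union of the non-open ones.

Aizenbud, Gourevitch and Kemarsky \cite{AGK} proved the following for quasi-split $\mathbf G$ and for $H$ with finitely many $P\times H$-double cosets. Let $Z$ be the union of the double cosets containing a point on whose stabilizer $\psi\times\chi$ is non-trivial. Then a $(U\times H,\psi\times\chi)$-equivariant distribution with wave-front set in $G\times\cN$ vanishes if it is supported in $Z$. For the group case and for Galois pairs $Z$ contains $S$, but in general it does not.

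We say that a distribution has \emph{bounded depth} if it belongs to finitely many Bernstein blocks (see \S\ref{subsec:depth}). This holds for all distributions that are finite under the Bernstein center $\fz$, which are the ones to which the theorem of \cite{AGK} is applied there. Our main theorem does not involve $H$ at all.

\begin{introthm}[see \S\ref{sec:main}]\label{thm:main}
Let $\xi\in\Sc^*(G)^{(U,\psi)}$ and $x\in\Supp\xi$. Let $\Phi$ be an $F$-analytic function, defined near $x$, that vanishes on $\Supp\xi$.
\begin{enumerate}[(i)]
\item If $WF(\xi)\subset G\times\cN$, then $\Phi$ vanishes on a neighborhood of $x$ in $Px$.
\item If $\xi$ has bounded depth, then $\Phi$ vanishes on a neighborhood of $x$ in $G$.
\end{enumerate}
In particular, a non-zero $\xi\in\Sc^*(G)^{(U,\psi)}$ of bounded depth has Zariski dense support.
\end{introthm}

Part (i) uses the tools of \cite{AGK} and contains its main theorem (see Remark \ref{rem:AGK}). Part (ii) is the substantial one. It replaces $Z$ by an arbitrary proper subvariety.

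\begin{introcor}[see \S\ref{sec:cors}]\label{cor:spher}
Let $\mathbf H$ be spherical and let $\xi\in\Sc^*(G)^{(U\times H,\psi\times\chi)}$ have bounded depth. Then $\Supp\xi$ is the closure of $(\Supp\xi)\setminus S$. In particular, if $\Supp\xi\subset S$ then $\xi=0$.
\end{introcor}

Here bounded depth cannot be replaced by the condition on the wave-front set. For example, if $G=\mathrm{GL}_2(F)$ and $H$ is the diagonal torus, then the measure $\psi^{-1}(u)\,du\,dh$ on $P=UH\subset S$ is equivariant, and its wave-front set is the conormal bundle to $P$, which lies in $G\times\cN$.

\subsection{Applications to non-vanishing of spherical Bessel functions}

Let $\pi$ be an irreducible smooth representation of $G$ with contragredient $\tilde\pi$. Let $\phi\in(\pi^*)^{(U,\psi)}$ and $v\in(\tilde\pi^*)^{(H,\chi)}$. For a test function $f$ the vector $\pi(f)v$ lies in $\pi$, and we put
$$\xi_{v,\phi}(f):=\langle\phi,\pi(f)v\rangle.$$
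Up to the inversion $g\mapsto g^{-1}$, this is the spherical Bessel distribution of \cite{AGK}. If $\mathbf H$ is spherical, its restriction to $G\setminus S$ is a locally constant function $j_{v,\phi}$, the \emph{spherical Bessel function}.

\begin{introcor}[see \S\ref{sec:cors}]\label{cor:Bessel}
For every spherical subgroup $\mathbf H$ and all non-zero $v,\phi$ we have $j_{v,\phi}\neq0$.
\end{introcor}

This answers the question raised at the end of \cite[\S4]{AGK}.

\subsection{Density of orbital integrals}

Suppose that $\mathbf G/\mathbf H$ is quasi-affine, for instance that $\mathbf H$ is reductive or unipotent. Then every double coset $UxH$ is closed. Put $\cI:=\Sc^*(G)^{(U\times H,\psi\times\chi)}$ and let $\cI_x\subset\cI$ consist of the distributions supported in $UxH$. The space $\cI_x$ is either zero or spanned by the orbital integral over $UxH$.

\begin{introthm}[see \S\ref{sec:dens}]\label{thm:dens}
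Assume that $\mathbf G/\mathbf H$ is quasi-affine, and let $G'\subset G$ be any non-empty Zariski open subset. Then $\sum_{x\in G'}\cI_x$ is weakly dense in $\cI$.
\end{introthm}

For $\mathbf G$ quasi-split, $\mathbf H$ reductive and spherical, $\chi=1$ and $G'=G\setminus S$, this is the conjecture of Aizenbud, Gourevitch and Sayag \cite[\S1.7]{AGS}. They describe the theorem of \cite{AGK} as a step towards it.

\subsection{Local integrability in the group case}

In the group case Corollary \ref{cor:spher} has a quantitative form. Let $\bar P$ be a parabolic subgroup opposite to $P$, with unipotent radical $\bar U$.

\begin{introthm}[see \S\ref{sec:reg}]\label{thm:reg}
Let $\chi$ be a non-degenerate character of $\bar U$ and let $\xi\in\Sc^*(G)^{(U\times\bar U,\psi\times\chi)}$ have bounded depth. Then $\xi$ is given by a locally integrable function on $G$, which is locally constant on $U\bar P$.
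\end{introthm}

Since $\bar U$ is conjugate to $U$, this covers the Bessel distributions of all generic irreducible representations of $G$. We do not treat local integrability for other spherical subgroups, nor fields of positive characteristic.

\subsection{Related results}

Corollary \ref{cor:Bessel} was known in the group case \cite[Appendix A]{LM} and for Galois pairs \cite{AGK}. For split real groups, the analogs of Corollaries \ref{cor:spher} and \ref{cor:Bessel} are proved in \cite{AG}, using Shalika's observation \cite{Sha} that the Casimir operator acts on a Whittaker-equivariant distribution as a vector field plus tangential terms. Our Lemma \ref{lem:Y} is a $p$-adic substitute for this observation.

For Kloosterman integrals on $\mathrm{GL}_n$ and on Hermitian matrices, the density in Theorem \ref{thm:dens} is due to Jacquet \cite{Jac}.

Local integrability of Bessel distributions was proved by Baruch for $\mathrm{GL}_2$ and $\mathrm{GL}_3$ \cite{Ba97,Ba04}. For split groups it is stated in the preprint \cite{Ch}. It was recently reduced to bounds for Kloosterman sums by Cai, Chai and Liu \cite{CCL}, and such bounds were proved for all split groups by Cai, Chai, Liu and Yang \cite{CCLY}. Thus the new part of Theorem \ref{thm:reg} is the case of non-split groups and of general distributions of bounded depth. Our proof rests on an $L^2$-estimate and does not use these works.

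Several of our tools are classical. Lemma \ref{lem:Howe} is the intertwining argument of Howe and Harish-Chandra \cite{How,HC}. The subgroups of \S\ref{subsec:Rod} and the idea of Lemma \ref{lem:idem} come from Rodier \cite{Rod} and M{\oe}glin--Waldspurger \cite{MW}. Proposition \ref{prop:stable} is a form of the stable integral of Lapid and Mao \cite{LM15}. Lemma \ref{lem:M} is akin to \cite[Theorem A]{AGS}, and Lemma \ref{lem:compact} to results of \cite{Ba05,LM13}.

\section{Preliminaries}\label{sec:prel}

\subsection{Conventions}

\begin{itemize}
\item $\fo$ is the ring of integers of $F$, $\varpi$ is a uniformizer, and $|\varpi|=q^{-1}$. We fix a character $\psi_0$ of $F$ that is trivial on $\fo$ but not on $\varpi^{-1}\fo$.
\item Gothic letters denote Lie algebras. We embed $\mathbf G$ in a general linear group, so that $\exp$ and $\log$ are the usual series and commute with conjugation.
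\item We identify $\fg^*$ with $\fg$ by a non-degenerate invariant symmetric form $\langle\,,\rangle$. For a lattice $\Lambda\subset\fg$ we put $\Lambda^\vee:=\{\zeta\mid\langle\zeta,\Lambda\rangle\subset\fo\}$.
\item $M=P\cap\bar P$, and $A$ is the maximal split torus of $M$. The height of roots of $A$ gives a grading $\fg=\bigoplus\fg_i$ with $\fg_0=\fm$ and $\fu=\bigoplus_{i>0}\fg_i$. Since $M/A$ is compact, every nilpotent element of $\fp$ lies in $\fu$.
\item For $X\in\fg$ we put $X\Phi(y):=\frac{d}{dt}\Phi(\exp(tX)y)|_{t=0}$. This identifies $T_y^*G$ with $\fg$.
\item $G$ acts on functions and distributions by left translations, and functions are viewed as distributions via a Haar measure. $\cH$ is the Hecke algebra of $G$. For a character $\theta$ of a compact subgroup $C$, the projector onto the $(C,\theta)$-eigenvectors is $e_{C,\theta}$, and $e_C:=e_{C,1}$.
\end{itemize}

We have $\psi(\exp X)=\psi_0(\langle Y,X\rangle)$ for a unique $Y\in\fg_{-1}$. Non-degeneracy of $\psi$ means that $Y$ has a non-zero component in $\fg_{-\alpha}$ for every simple root $\alpha$.

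\begin{lem}\label{lem:sl2}$ $
\begin{enumerate}
\item There is $a\in A$ that acts on each $\fg_i$ by $\varpi^{-2i}$.
\item The map $\ad Y:\fg_i\to\fg_{i-1}$ is injective for $i\geq1$ and surjective for $i\leq0$. In particular, $\fm$ and $Y$ generate the Lie algebra $\bar\fp$.
\item Let $\bar Q\supset\bar P$ be a parabolic subgroup and $g\in G$. If $Y\in\Ad(g)\bar\fq$, then $g\in\bar Q$.
\end{enumerate}
\end{lem}

\begin{proof}
By the graded Jacobson--Morozov theorem, $Y$ belongs to an $\mathfrak{sl}_2$-triple $(E,h,Y)$ with $h\in\fm$. The cocharacter attached to $h$ has values in $M$, hence in $A$. The relation $[h,Y]=-2Y$ gives $\alpha(h)=2$ for all simple $\alpha$, so $h$ acts on $\fg_i$ by $2i$. This implies (1) and (2).

For (3), write $g=\bar u\sigma\bar q$ with $\bar u\in\bar U$, $\sigma\in N_G(A)$ and $\bar q\in\bar Q$. The graded subalgebra $\Ad(\sigma)\bar\fq$ contains $\fm$ and $\Ad(\bar u^{-1})Y\in Y+\bigoplus_{i\leq-2}\fg_i$. Hence it contains $Y$, and thus $\bar\fp$. Conjugate parabolic subgroups containing $\bar P$ coincide, so $\sigma\in\bar Q$.
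\end{proof}

\subsection{Wave-front set}

We use the wave-front set as defined in \cite[\S2.2]{AGK}, and only through the following two facts.

\begin{thm}[{\cite[Theorems 4.1.5 and 4.1.2]{Aiz}}]\label{thm:WF}
Let $\xi$ be a distribution on an $F$-analytic manifold and $x\in\Supp\xi$.
\begin{enumerate}
\item If an $F$-analytic group $R$ acts on the manifold and transforms $\xi$ by a character, then $WF_x(\xi)$ annihilates $T_x(Rx)$.
\item If $\xi$ is supported in a submanifold, then $WF_x(\xi)$ contains the conormal space to this submanifold at $x$.
\end{enumerate}
\end{thm}

\subsection{Bounded depth}\label{subsec:depth}

A smooth representation $V$ of $G$ has \emph{bounded depth} if it is generated by $V^K$ for some compact open subgroup $K$. By \cite{BD} this holds if and only if $V$ belongs to finitely many Bernstein blocks, so the property passes to subquotients. A distribution $\xi$ has bounded depth if the representation $\cH\xi$ does. The non-zero projections of $\xi$ to the blocks are linearly independent elements of $\fz\xi$. Therefore $\fz$-finite distributions have bounded depth.

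\begin{lem}\label{lem:Howe}
For every $V$ of bounded depth there is a bounded set $\cB\subset\fg$ with the following property. Let $\Lambda\subset\fg$ be a lattice such that $\exp\Lambda$ is defined and lies in a compact subgroup. Suppose that $\zeta\in\fg$ and $0\neq v\in V$ satisfy $\exp(X)v=\psi_0(\langle\zeta,X\rangle)v$ for all $X\in\Lambda$. Then $\zeta+\Lambda^\vee$ meets $\Ad(G)\cB$.
\end{lem}

\begin{proof}
Let $V^K$ generate $V$, and choose a lattice $\Lambda_0$ with $\exp\Lambda_0\subset K$. The compact open subgroup $C$ generated by $\exp\Lambda$ acts on $v$ by a character $\theta$. Since $e_{C,\theta}V\neq0$, we have $e_{C,\theta}\,gV^K\neq0$ for some $g\in G$. Then $\theta$ is trivial on $C\cap gKg^{-1}$, so
$$\zeta\in(\Lambda\cap\Ad(g)\Lambda_0)^\vee=\Lambda^\vee+\Ad(g)\Lambda_0^\vee.$$
Take $\cB:=\Lambda_0^\vee$.
\end{proof}

\subsection{Rodier's subgroups}\label{subsec:Rod}

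Put $\omega(X,X'):=\langle Y,[X,X']\rangle$. Choose lattices $L_i\subset\fg_i$ for $i\leq0$, with $Y\in L_{-1}$. For $i\geq1$ put
$$L_i:=\{X\in\fg_i\mid\omega(X,L_{1-i})\subset\fo\},$$
which is a lattice by Lemma \ref{lem:sl2}(2). Let $L:=\bigoplus L_i$, and let $\|\cdot\|$ be the norm on $\fg$ with unit ball $L$. Then $\omega(L,L)\subset\fo$. We write $X=X_-+X_+$ with $X_-\in\bar\fp$ and $X_+\in\fu$.

From now on $n$ is a sufficiently large integer. Then $K_n:=\exp(\varpi^nL)$ is a compact open subgroup. It is the product of its intersections with $\bar U$, $M$ and $U$, and these are the exponentials of the corresponding parts of $\varpi^nL$. For $X\in\varpi^nL$ put
$$\theta_n(\exp X):=\psi_0\big(\varpi^{-2n}\beta(X)\big),\qquad\beta(X):=\langle Y,X\rangle-\tfrac12\omega(X_-,X_+).$$

\begin{lem}\label{lem:theta}
Fix $k\geq0$. There is $r_0$ such that the following holds for all large $n$.
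\begin{enumerate}
\item $\theta_n$ is a character of $K_n$.
\item Every $g\in(K_{n-k}\cap U)\setminus K_n$ normalizes $K_n$ and does not fix $\theta_n$.
\item Let $t\in\varpi^{r_0}\fo$. Then $\exp(tY)$ normalizes $K_n$ and fixes $\theta_n$. For $X\in2\varpi^nL$, the element $\exp(X+tY)\exp(-tY)$ lies in $K_n$, and $\theta_n$ takes the value $\psi_0(\varpi^{-2n}\langle Y,X\rangle)$ on it.
\end{enumerate}
\end{lem}

The proof is a computation with the Baker--Campbell--Hausdorff formula, given in Appendix \ref{app}.

Put $J_n:=a^nK_na^{-n}=\exp\big(\bigoplus_i\varpi^{(1-2i)n}L_i\big)$, and let $\psi_n$ be the character of $J_n$ obtained from $\theta_n$ by conjugation. The groups $U_n:=J_n\cap U$ increase and exhaust $U$, and $\psi_n=\psi$ on $U_n$. The groups $\bar P_n:=J_n\cap\bar P$ shrink to $\{1\}$, and $\psi_n=1$ on $\bar P_n$. Moreover,
\begin{equation}\label{eq:Pn}
\bar P_n\subset K_{3n}\exp(\varpi^nL_0).
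\end{equation}
Put $e_n^+:=e_{U_n,\psi}$, $e_n^-:=e_{\bar P_n}$ and $e_n:=e_{J_n,\psi_n}=e_n^+e_n^-=e_n^-e_n^+$.

\begin{lem}\label{lem:idem}
For all large $n$ and all $m\geq n$ we have $e_ne_m^+e_n=[U_m:U_n]^{-1}e_n$.
\end{lem}

\begin{proof}
If $k$ is twice the maximal height of a root, then $a^{-n}U_{n+1}a^n\subset K_{n-k}$. By Lemma \ref{lem:theta}(2), $e_nue_n=0$ for $u\in U_{n+1}\setminus U_n$. This proves the case $m=n+1$. In general, $e_ne_{n+1}=e_ne_{n+1}^+$ and $e_{n+1}e_n=e_{n+1}^+e_n$. By induction on $m-n$ we get
$$e_ne_m^+e_n=e_n(e_{n+1}e_m^+e_{n+1})e_n=[U_m:U_{n+1}]^{-1}e_ne_{n+1}^+e_n=[U_m:U_n]^{-1}e_n.\qedhere$$
\end{proof}

\begin{prop}\label{prop:stable}
Let $\varphi$ be a function on $G$ fixed by an open subgroup, and let $n$ be large and such that $\bar P_n$ fixes $\varphi$. Put $\varphi_m:=\vol(U_m)e_m^+\varphi$. Then $\varphi_m$ converges weakly to a $(U,\psi)$-equivariant distribution $\xi_\varphi$ of bounded depth. We have $\cH\xi_\varphi\subset\cH\varphi$, and $e_l\xi_\varphi=\varphi_l$ for all $l\geq n$.
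\end{prop}

\begin{proof}
For $m\geq l\geq n$, Lemma \ref{lem:idem} gives
$$e_l^-\varphi_m=\vol(U_m)\,e_le_m^+e_l\varphi=\vol(U_l)\,e_l\varphi=\varphi_l.$$
Every test function is $\bar P_l$-invariant for large $l$, so the values of $\varphi_m$ on it stabilize. The limit $\xi_\varphi$ is $(U,\psi)$-equivariant, and $e_l\xi_\varphi=e_l^-\xi_\varphi=\varphi_l$. For $h\in\cH$ and large $l$ we have $h\xi_\varphi=he_l^-\xi_\varphi=h\varphi_l\in\cH\varphi$. Finally, $\cH\varphi$ is generated by one vector and thus has bounded depth.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

The next two lemmas show that, in bounded depth, certain vectors are fixed by more elements than their definition suggests.

\begin{lem}\label{lem:M}
Let $V$ have bounded depth and let $k\geq0$. For all large $n$, every $v\in V$ that is fixed by $K_{3n}$ and by $K_{2n}\cap U$ is also fixed by $\exp(\varpi^{3n-k}L_0)$.
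\end{lem}

\begin{proof}
For large $n$, $\exp$ induces a group isomorphism $\varpi^{2n}L/\varpi^{3n}L\simeq K_{2n}/K_{3n}$. So we may assume that $v\neq0$ and that $\exp(X)v=\psi_0(\langle\zeta_n,X\rangle)v$ for $X\in\varpi^{2n}L$. The hypotheses say that
$$\zeta_n\in\varpi^{-3n}L^\vee\cap(\fp+\varpi^{-2n}L^\vee).$$
By Lemma \ref{lem:Howe} we may choose $\zeta_n\in\Ad(G)\cB$, so that its characteristic polynomial is bounded independently of $n$.

Suppose that the lemma fails for infinitely many $n$. For these $n$ we obtain $\zeta_n$ as above with $\langle\varpi^{3n}\zeta_n,L_0\rangle\not\subset\varpi^k\fo$. A limit point of the bounded sequence $\varpi^{3n}\zeta_n$ is then a nilpotent element of $\fp$ that is not orthogonal to $\fm$. This is impossible, since such an element lies in $\fu$.
\end{proof}

\begin{lem}\label{lem:Y}
Let $V$ have bounded depth. There is $r$ such that for all large $n$, every vector in $e_nV$ is fixed by $\exp(tY)$ for all $t\in\varpi^{2n+r}\fo$.
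\end{lem}

\begin{proof}
After conjugation by $a^n$, we have to show that every $(K_n,\theta_n)$-eigenvector $v$ is fixed by $\exp(\varpi^r\fo Y)$. By Lemma \ref{lem:theta}(3) we may assume that $v\neq0$ and that $\exp(tY)v=\tau(t)v$ for some character $\tau$ of $\varpi^{r_0}\fo$. The same lemma gives
$$\exp(X+tY)v=\psi_0(\varpi^{-2n}\langle Y,X\rangle)\,\tau(t)\,v\qquad(X\in2\varpi^nL,\ t\in\varpi^{r_0}\fo).$$
The scalar on the right therefore defines a character of the lattice $\Lambda:=2\varpi^nL+\varpi^{r_0}\fo Y$. By Lemma \ref{lem:Howe}, this character is $\psi_0(\langle\zeta,\cdot\rangle)$ for some $\zeta\in\Ad(G)\cB$. In particular $\langle\zeta,\zeta\rangle=O(1)$. Here and below the implied constants do not depend on $n$ or $v$.

Taking $t=0$, we see that $\zeta=\varpi^{-2n}Y+\zeta'$ with $\|\zeta'\|=O(q^n)$. Since $\langle Y,Y\rangle=0$, we get
$$2\varpi^{-2n}\langle\zeta,Y\rangle=\langle\zeta,\zeta\rangle-\langle\zeta',\zeta'\rangle=O(q^{2n}).$$
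Thus $\langle\zeta,Y\rangle=O(1)$. Hence $\tau(t)=\psi_0(t\langle\zeta,Y\rangle)$ is trivial on $\varpi^r\fo$ for some $r\geq r_0$ independent of $n$ and $v$.
\end{proof}

Let $\xi\in\Sc^*(G)^{(U,\psi)}$ and $\Sigma:=\Supp\xi$. For an open set $\Omega\subset G$, let $I(\Omega)$ be the space of analytic functions on $\Omega$ that vanish on $\Sigma\cap\Omega$. Put
$$\fs:=\{X\in\fg\mid X\,I(\Omega)\subset I(\Omega)\text{ for all }\Omega\}.$$
This is a Lie subalgebra. It contains $\fu$, because $\Sigma$ is $U$-invariant.

\begin{lem}\label{lem:Taylor}
Let $x\in\Sigma\cap\Omega$ and $\Phi\in I(\Omega)$. Then $\Phi(\exp(X)y)=0$ for all $(X,y)\in\fs\times\Sigma$ close enough to $(0,x)$.
\end{lem}

\begin{proof}
Near $(0,x)$, the analytic function $\Phi(\exp(X)y)$ equals its Taylor series $\sum_jX^j\Phi(y)/j!$ in $X$. Every term vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
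By Lemma \ref{lem:Taylor}, it is enough to show that $\fp\subset\fs$ in case (i) and that $\fs=\fg$ in case (ii). The last assertion of the theorem then follows, since a non-zero regular function on $\mathbf G$ does not vanish on any non-empty open subset of $G$. Fix $\Phi\in I(\Omega)$ and an arbitrary $x\in\Sigma\cap\Omega$.

(i) Suppose that $d_x\Phi\neq0$. Then the zero set of $\Phi$ is a submanifold near $x$. By Theorem \ref{thm:WF} we have $d_x\Phi\in WF_x(\xi)\subset\fu^\perp\cap\cN=\fp\cap\cN=\fu$. Thus in all cases $d_x\Phi$ annihilates $\fp$, and so $\fp\subset\fs$.

(ii) Put $V:=\cH\xi$. Shrink $\Omega$ to $K_lx$ with $l$ large. Then there is a constant $C$ such that for all $y\in\Omega$, $n\geq l$, $\kappa\in K_n$, $X\in L$ and $t\in\varpi^l\fo$ we have
\begin{equation}\label{eq:Lip}
|\Phi(\kappa y)-\Phi(y)|\leq Cq^{-n},\qquad|\Phi(\exp(tX)y)-\Phi(y)-tX\Phi(y)|\leq C|t|^2.
\end{equation}
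We use the following observation. If compact subgroups $C_n$ shrink to $\{1\}$, then $\Supp(e_{C_n}\xi)\subset C_n\Sigma$. Moreover, $e_{C_n}\xi$ and $\xi$ agree on any given test function for large $n$, so there are points $y_n\in\Supp(e_{C_n}\xi)$ with $y_n\to x$.

\emph{Step 1: $\fm\subset\fs$.} Let $v_n:=e_{K_{3n}}\xi\in V$ and choose $y_n\in\Supp v_n$ with $y_n\to x$. By \eqref{eq:Lip}, $|\Phi|\leq Cq^{-3n}$ on $\Omega\cap\Supp v_n$. For large $n$ the group $K_{2n}\cap U$ normalizes $K_{3n}$ and lies in $\ker\psi$, so it fixes $v_n$. Fix $X\in L_0$ and $k\geq0$, and put $t:=\varpi^{3n-k}$. By Lemma \ref{lem:M}, $\exp(tX)y_n\in\Supp v_n$ for large $n$. Now \eqref{eq:Lip} gives
$$|X\Phi(y_n)|\leq C(q^{-k}+q^{k-3n}).$$
Letting first $n$ and then $k$ tend to infinity, we obtain $X\Phi(x)=0$.

\emph{Step 2: $Y\in\fs$.} Let $v_n:=e_n\xi=e_{\bar P_n}\xi\in e_nV$ and choose $y_n\in\Supp v_n$ with $y_n\to x$. By Step 1 and Lemma \ref{lem:Taylor}, after increasing $l$ we may assume that $\Phi$ vanishes on $\Omega\cap\exp(\varpi^lL_0)\Sigma$. By \eqref{eq:Pn} and \eqref{eq:Lip}, it follows that $|\Phi|\leq Cq^{-3n}$ on $\Omega\cap\Supp v_n$. Put $t:=\varpi^{2n+r}$. By Lemma \ref{lem:Y}, $\exp(tY)y_n\in\Supp v_n$ for large $n$. Hence
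$$|Y\Phi(y_n)|\leq C(q^{r-n}+q^{-2n-r}),$$
and so $Y\Phi(x)=0$.

Thus $\fs$ contains $\fu$, $\fm$ and $Y$. By Lemma \ref{lem:sl2}(2), $\fs=\fg$.
\end{proof}

\section{Proof of Corollaries \ref{cor:spher} and \ref{cor:Bessel}}\label{sec:cors}

\begin{proof}[Proof of Corollary \ref{cor:spher}]
The double coset $PxH$ is open if and only if $\fp+\Ad(x)\fh=\fg$. Hence $S$ lies in the zero set of a non-zero regular function $\Phi$. If $\Supp\xi$ were contained in $S$ near one of its points, then $\Phi$ would vanish on an open set by Theorem \ref{thm:main}(ii). This is impossible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Bessel}]
The distribution $\xi:=\xi_{v,\phi}$ is $(U\times H,\psi\times\chi)$-equivariant. It is an eigenvector for $\fz$, so it has bounded depth. By \cite[Theorem A]{AGS}, a $\fz$-finite distribution has wave-front set in $G\times\cN$. For $x\notin S$, Theorem \ref{thm:WF}(1) then gives $WF_x(\xi)\subset(\fp+\Ad(x)\fh)^\perp=0$. So $j_{v,\phi}$ is a locally constant function, as in \cite{AGK}.

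The vectors $\pi(f)v$ form a non-zero subrepresentation of $\pi$, which must be all of $\pi$. Hence $\xi\neq0$, and Corollary \ref{cor:spher} gives $j_{v,\phi}\neq0$.
\end{proof}

\begin{rem}\label{rem:AGK}
The main theorem of \cite{AGK} follows from Theorem \ref{thm:main}(i). In its setting, suppose that $\xi\neq0$. Let $\cO$ be a $P\times H$-double coset of maximal dimension among those that meet $\Supp\xi$, and let $x\in\cO\cap\Supp\xi$. Let $\cO_c\subset\cO$ be the set of points on whose stabilizers $\psi\times\chi$ is trivial. It is Zariski closed in $\cO$ by \cite[Lemma 3.3]{AGK}. Near $x$ the support of $\xi$ lies in $\cO$, and hence in $\cO_c$ by \cite[\S6]{BZ}. By Theorem \ref{thm:main}(i), every regular function that vanishes on $\cO_c$ vanishes on $Px$. Thus $\cO_c=\cO$, that is, $x\notin Z$.
\end{rem}

\section{Proof of Theorem \ref{thm:dens}}\label{sec:dens}

\begin{lem}\label{lem:Ros}
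Let $\mathbf G/\mathbf H$ be quasi-affine. There is a $U\times H$-invariant regular map $p=(p_0,\dots,p_s):G\to F^{s+1}$ with $p_0\neq0$ such that $p^{-1}(p(x))=UxH$ whenever $p_0(x)\neq0$.
\end{lem}

\begin{proof}
Put $\mathbf X:=\mathbf G/\mathbf H$. By Rosenlicht's theorem \cite[Theorem 2.3]{PV}, finitely many $\mathbf U$-invariant rational functions separate the orbits in a dense open $\mathbf U$-stable subset $\mathbf X'$. Since $\mathbf U$ is unipotent, every non-zero $\mathbf U$-stable ideal in $F[\mathbf X]$ contains a non-zero invariant. As $\mathbf X$ is quasi-affine, it follows that these functions are ratios of invariant regular functions, and that some non-zero invariant regular function vanishes outside $\mathbf X'$.

Let $p_0$ be the product of this last function and of the denominators. Let $p_1,\dots,p_s$ be all the numerators and denominators. Then the fiber of $p$ through a point $y\in\mathbf X(F)$ with $p_0(y)\neq0$ is $\mathbf Uy$. Finally, $(\mathbf Uy)(F)=Uy$, because the stabilizer of $y$ is unipotent and so has trivial first Galois cohomology.
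\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dens}]
To simplify signs, we prove the theorem with $\psi^{-1}$ in place of $\psi$. Integration along $H$ identifies the twisted $H$-coinvariants of the space of test functions with a compactly induced representation $V$. It consists of the locally constant functions on $G$ that transform on the right by a certain character of $H$ and have compact support modulo $H$. Then $\cI$ is dual to the space $V_{U,\psi}$ of coinvariants, and $\cI_x$ consists of the functionals that factor through restriction to $UxH$.

Let $\varphi\in V$ be annihilated by $\cI_x$ for all $x\in G'$. We have to show that $\varphi$ vanishes in $V_{U,\psi}$. Let $n$, $\varphi_m$ and $\xi_\varphi$ be as in Proposition \ref{prop:stable}.

Take $x\in G'$ with $p_0(x)\neq0$. By assumption, $\varphi|_{UxH}$ vanishes in the $(U,\psi)$-coinvariants of the space of restrictions to $UxH$. Since the groups $U_l$ exhaust $U$, this means that $\varphi_l|_{UxH}=0$ for some $l\geq n$. By Lemma \ref{lem:Ros}, the compact set $D:=p(\Supp\varphi_l)$ does not contain $p(x)$. For $m\geq l$, the function $\varphi_m$ is a linear combination of $U$-translates of $\varphi_l$, so it is supported in the closed set $p^{-1}(D)$. Therefore $x\notin\Supp\xi_\varphi$.

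We have shown that $\Supp\xi_\varphi$ lies in the proper Zariski closed set $(G\setminus G')\cup\{p_0=0\}$. Since $\xi_\varphi$ is $(U,\psi)$-equivariant and has bounded depth, Theorem \ref{thm:main} gives $\xi_\varphi=0$. Hence $\vol(U_n)e_n^+\varphi=e_n\xi_\varphi=0$, and so $\varphi$ vanishes in $V_{U,\psi}$.
\end{proof}

\section{Proof of Theorem \ref{thm:reg}}\label{sec:reg}

Let $\cW$ be the space of functions $W$ on $G$ that are fixed by an open subgroup and satisfy $W(g\bar u)=\chi(\bar u)W(g)$ for $\bar u\in\bar U$. Let $\cW_c\subset\cW$ consist of the functions with compact support modulo $\bar U$. The character $\chi$ is unitary, so we can equip $\cW_c$ with the norm $\|\cdot\|_2$ of $L^2(G/\bar U)$.

Let $\bar Q\supset\bar P$ be a parabolic subgroup with unipotent radical $\bar U_Q$ of dimension $d$. Let $w_Q$ span the line $\bigwedge^d\bar\fu_Q$. This line is a weight space of $A$ in $\bigwedge^d\fg$, and we denote its weight by $\lambda_Q$. Let $\Delta_Q(g)$ be the coefficient of $w_Q$ in $\Ad(g)w_Q$. The regular function $\Delta_Q$ is $U\times\bar U$-invariant, transforms by $\lambda_Q$ under $A$ on both sides, and is non-zero exactly on $U\bar Q$. For $\bar Q=\bar P$ we write simply $w$ and $\Delta$.

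\subsection{Reduction to compact support}

\begin{lem}\label{lem:BH}
Let $\xi$ be as in Theorem \ref{thm:reg}. For large $n$ we have $\xi=\xi_W$, where $W:=\vol(U_n)^{-1}e_n\xi\in\cW$.
\end{lem}

\begin{proof}
Let $\Gamma$ be the quotient of $\cH$ by the span of the elements $hu-\psi(u)h$, where $h\in\cH$ and $u\in U$. It is compactly induced from a non-degenerate character of $U$. By \cite[Theorem 4.2]{BH}, each Bernstein component of such a representation is finitely generated (see also \cite{ABS}). So the projection $\Gamma'$ of $\Gamma$ to the finitely many blocks occurring in $\cH\xi$ is finitely generated. Every $h\in\cH$ has the same image in $\Gamma$ as $he_n$ for all large $n$. Hence, for large $n$, the image of $e_n$ generates $\Gamma'$.

Put $\xi':=\xi-\xi_W$. By Proposition \ref{prop:stable}, $\cH\xi'\subset\cH\xi$ and $e_n\xi'=0$. The map $h\mapsto h\xi'$ factors through $\Gamma'$ and kills its generator. Thus $\xi'=0$.
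\end{proof}

\begin{lem}\label{lem:compact}
Let $n$ be large, $W\in e_n\cW$, and let $\Omega\subset G$ be compact. Then $\Supp W\cap U\Omega\bar U$ is relatively compact modulo $\bar U$.
\end{lem}

\begin{proof}
Write $G=G_0A\bar U$ with $G_0$ a compact set. Let $g=\kappa b\in\Supp W\cap U\Omega\bar U$ with $\kappa\in G_0$ and $b\in A$. We have to bound $b$, and our bounds may depend on $n$ and $\Omega$. Since $W(g)\neq0$, we have
\begin{equation}\label{eq:rel}
\chi(b^{-1}\bar ub)=\psi_n(\kappa\bar u\kappa^{-1})^{-1}\qquad\text{for all }\bar u\in\bar U\cap\kappa^{-1}J_n\kappa.
\end{equation}
The right-hand side equals $1$ on a fixed neighborhood of the identity. As $\chi$ is non-degenerate, $|\alpha(b)|$ is bounded above for all simple roots $\alpha$.

Fix a simple root $\alpha$, and let $\bar Q$ be the maximal parabolic subgroup with $\fg_{-\alpha}\subset\bar\fu_Q$. Suppose that $|\alpha(b)|$ is so small that the left-hand side of \eqref{eq:rel} equals $1$ on the bounded set $\bar U_Q\cap G_0^{-1}J_nG_0$. Put $\kappa':=a^{-n}\kappa$. Then $\theta_n$ is trivial on $K_n\cap\kappa'\bar U_Q\kappa'^{-1}$. By Lemma \ref{lem:theta}(3) with $t=0$, this gives
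$$Y\in\Ad(\kappa')\bar\fq+\tfrac12\varpi^nL^\vee.$$
By Lemma \ref{lem:sl2}(3) and the compactness of $G/\bar Q$, for large $n$ this forces $\kappa'\bar Q$ into a fixed compact subset of $U\bar Q/\bar Q$. Translating by $a^n$, we find that $|\Delta_Q(\kappa)|$ is bounded below. On the other hand, $\Delta_Q(\kappa)\lambda_Q(b)=\Delta_Q(g)$ is bounded, because $g\in U\Omega\bar U$. So $|\lambda_Q(b)|$ is bounded above. Now $\lambda_Q^{-1}$ is a product of simple roots in which $\alpha$ occurs. Hence $|\alpha(b)|$ is bounded below.

Finally, $|\nu(b)|$ is bounded above and below for every $F$-rational character $\nu$ of $\mathbf G$, since $\nu$ is trivial on $U$ and $\bar U$. Together these bounds confine $b$ to a compact set.
\end{proof}

\subsection{An estimate near the complement of the open cell}

The function $\rho(g):=|\Delta(g)|/\|\Ad(g)w\|$ is continuous on $G/\bar P$. Here we use any fixed norm on the exterior power.

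\begin{lem}\label{lem:poly}
Fix $r$. There is $\delta>0$ such that, uniformly in $g\in G$ and $\varepsilon>0$,
$$\vol\{t\in\varpi^r\fo\mid\rho(\exp(tY)g)\leq\varepsilon\}\ll\varepsilon^\delta.$$
\end{lem}

\begin{proof}
The vector $\Ad(\exp(tY)g)w$ is a polynomial in $t$, of degree at most some $d_0\geq1$ independent of $g$. Its leading coefficient is killed by $Y$. This coefficient is a multiple of $\Ad(g_\infty)w$, where $g_\infty\bar P$ is a limit point of $\exp(tY)g\bar P$ as $|t|\to\infty$. Thus $Y\in\Ad(g_\infty)\bar\fp$, and $g_\infty\in\bar P$ by Lemma \ref{lem:sl2}(3). Hence the polynomial $\Delta(\exp(tY)g)$ is non-zero. By compactness of $G/\bar P$, its largest coefficient has absolute value $\gg\|\Ad(g)w\|$.

If the set in question has measure $\mu>0$, it contains $d_0+1$ points at mutual distances $\gg\mu$. At these points $|\Delta(\exp(tY)g)|\ll\varepsilon\|\Ad(g)w\|$. Lagrange interpolation gives $1\ll\varepsilon\mu^{-d_0}$, so we can take $\delta=1/d_0$.
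\end{proof}

\begin{lem}\label{lem:L2}
Let $\varphi\in e_n\cW_c$ with $n$ large. There are $N\geq1$ and $\delta>0$ such that for all large $l$ and all $m\geq l$,
$$\int_{\{|\Delta|<q^{-Nl}\}\subset G/\bar U}|\varphi_m|^2\ll q^{-\delta l}\vol(U_m).$$
\end{lem}

\begin{proof}
The operators $e_l$ and $e_m^+$ are orthogonal projections. By Lemma \ref{lem:idem},
\begin{equation}\label{eq:isom}
\|e_m^+\varphi'\|_2^2=[U_m:U_l]^{-1}\|\varphi'\|_2^2\qquad\text{for }\varphi'\in e_l\cW_c\text{ and }m\geq l\geq n.
\end{equation}
In particular $\|\varphi_l\|_2^2\ll\vol(U_l)$. Let $E\subset G/\bar U$ be the union of the $J_l$-orbits that meet $\{|\Delta|<q^{-Nl}\}$. We first show that for a suitable $N$,
\begin{equation}\label{eq:E}
\|1_E\varphi_l\|_2^2\ll q^{-\delta l}\vol(U_l).
\end{equation}

Suppose that $a^lg\in E\cap\Supp\varphi_l$. Then $g\in a^{-l}U_l\Supp\varphi$, so $\|\Ad(g)w\|\geq q^{-cl}$ for a constant $c$. Also, there is $\kappa\in K_l$ with $|\Delta(a^l\kappa g)|<q^{-Nl}$. After increasing $c$, this gives $|\Delta(\kappa g)|\leq q^{(c-N)l}$. The constant $c$ depends neither on $l$ nor on $N$, and we take $N\geq2c+1$. Since $|\Delta(\kappa g)-\Delta(g)|\ll q^{-l}\|\Ad(g)w\|$, we conclude that $\rho(g)\ll q^{-l}$.

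By Lemma \ref{lem:Y} for $V=\cH\varphi$, the function $g\mapsto\varphi_l(a^lg)$ is left invariant under $\exp(\varpi^r\fo Y)$. Averaging over this group and applying Lemma \ref{lem:poly}, we obtain \eqref{eq:E}.

Now $\varphi_m=[U_m:U_l]e_m^+\varphi_l$. The set $\{|\Delta|<q^{-Nl}\}$ is $U$-invariant and contained in $E$, so on this set we may replace $\varphi_l$ by $1_E\varphi_l\in e_l\cW_c$. By \eqref{eq:isom}, the integral in the lemma is at most $[U_m:U_l]\,\|1_E\varphi_l\|_2^2$. It remains to apply \eqref{eq:E}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Let $\Omega\subset G/\bar U$ be compact and open. By Lemma \ref{lem:BH}, $\xi=\xi_W$ with $W\in e_n\cW$ and $n$ large. By Lemma \ref{lem:compact}, we can multiply $W$ by the characteristic function of a $J_n$-stable compact open subset of $G/\bar U$ to obtain $\varphi\in e_n\cW_c$ that agrees with $W$ on $U\Omega$. Then $\xi=\lim\varphi_m$ over $\Omega$. We will show that $\varphi_m$ converges in $L^1(\Omega)$.

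The $U$-component of an element of $U\bar P$ is a regular function on $\{\Delta\neq0\}$. Hence, if $g\in\Omega$, $\Delta(g)\neq0$ and $u^{-1}g\in\Supp\varphi$, then $\|\log u\|\ll|\Delta(g)|^{-N'}$ for some constant $N'$. Also, $U_m$ contains every $u\in U$ with $\|\log u\|\leq q^m$. So there is $0<\eta\leq1$ such that for large $m$,
\begin{equation}\label{eq:stab}
\varphi_{m+1}=\varphi_m\quad\text{on }\Omega\cap\{|\Delta|\geq q^{-\eta m}\}.
\end{equation}
In particular, $\xi$ is a locally constant function on $U\bar P$.

The representation $L^2(G/\bar U)$ is unitarily induced from $\bar P$. By the Cauchy--Schwarz inequality, $\langle g1_\Omega,1_\Omega\rangle\ll\Xi(g)$, where $\Xi$ is Harish-Chandra's function. By \cite[Proposition II.4.5]{Wal}, there is $d_1$ such that $\int_U\Xi(u)(1+\sigma(u))^{-d_1}du<\infty$, where $\sigma$ is the logarithm of a height function on $G$. Since $\sigma\ll m$ on $U_m$, we get
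$$\|e_{U_m}1_\Omega\|_2^2=\vol(U_m)^{-1}\int_{U_m}\langle u1_\Omega,1_\Omega\rangle\,du\ll m^{d_1}\vol(U_m)^{-1}.$$

Put $l:=\lfloor\eta m/N\rfloor$ and $R:=\{|\Delta|<q^{-Nl}\}$. The function $1_R|\varphi_m|$ is $U_m$-invariant. Therefore, by Lemma \ref{lem:L2},
$$\int_{\Omega\cap R}|\varphi_m|=\langle1_R|\varphi_m|,\,e_{U_m}1_\Omega\rangle\ll q^{-\delta l/2}\,m^{d_1/2}.$$
The same bound holds for $\varphi_{m+1}$. By \eqref{eq:stab}, $\varphi_{m+1}-\varphi_m$ vanishes on $\Omega\setminus R$. Hence $\sum_m\|\varphi_{m+1}-\varphi_m\|_{L^1(\Omega)}<\infty$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:theta}}\label{app}

All implied constants below are independent of $n$.

(1) Let $X,X'\in\varpi^nL$. Then
$$X'':=\log(\exp X\exp X')=X+X'+\tfrac12[X,X']+O(q^{-3n}).$$
The form $\omega$ vanishes on $\bar\fp\times\bar\fp$ and on $\fu\times\fu$, so $\omega(X,X')=\omega(X_-,X'_+)-\omega(X'_-,X_+)$. Therefore
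$$\beta(X'')-\beta(X)-\beta(X')=-\omega(X'_-,X_+)+O(q^{-3n}).$$
For large $n$ this lies in $\varpi^{2n}\fo$.

(2) Write $g=\exp X'$ with $X'\in\varpi^{n-k}L\cap\fu$, and let $X\in\varpi^nL$. Then $\Ad(g)X=X+[X',X]+O(q^{-3n})$. So for large $n$ the element $g$ normalizes $K_n$, and
$$\beta(\Ad(g)X)=\beta(X)+\omega(X',X)+O(q^{-3n}).$$
If $g$ fixes $\theta_n$, then $\omega(X',\varpi^nL)\subset\varpi^{2n}\fo$. By the definition of $L_i$ for $i\geq1$, this means that $X'\in\varpi^nL$, that is, $g\in K_n$.

(3) The operator $\Ad(\exp tY)$ preserves $\langle Y,\cdot\rangle$ and changes $X$ by $O(|t|\,\|X\|)$. So it changes $\beta(X)$ by $O(|t|\,\|X\|^2)$. This gives the first assertion when $r_0$ is large.

For the second assertion, put
$$T(t,X):=\log\big(\exp(X+tY)\exp(-tY)\big)-X.$$
This function is analytic near $(0,0)$ and vanishes if $t=0$ or $X=0$. Thus $\|T\|\ll|t|\,\|X\|$. Its part that is linear in $X$ equals $\sum_{j\geq1}(t\ad Y)^jX/(j+1)!$, which is orthogonal to $Y$. Thus $|\langle Y,T\rangle|\ll|t|\,\|X\|^2$. For large $r_0$ and $X\in2\varpi^nL$, we get $X+T\in2\varpi^nL$ and $\langle Y,T\rangle\in\varpi^{2n}\fo$. On $2\varpi^nL$ the quadratic term of $\beta$ takes values in $\varpi^{2n}\fo$. Hence $\beta(X+T)\equiv\langle Y,X\rangle$ modulo $\varpi^{2n}\fo$, as required.\qed

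\end{document}
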